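\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{notn}[lem]{Notation}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ov}{\overline}
\newcommand{\til}{\widetilde}
\newcommand{\cha}{\operatorname{char}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\bF}{\mathbf F}
\newcommand{\bK}{\mathbf K}
\newcommand{\bV}{\mathbf V}
\newcommand{\bR}{\mathbf R}

\title[Function fields over dyadic fields]{The $u$-invariant of function fields in several variables over dyadic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

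\begin{document}

\begin{abstract}
We show that the largest $u$-invariant of a function field in $d$ variables doubles in passing from the residue field $k$ to a complete discretely valued field of characteristic unequal to $2$. The residue field is arbitrary, and may be imperfect of characteristic $2$. In characteristic $2$ we obtain the sharp bound $2^{d+2}[k:k^2]$, which Parimala and Suresh conjectured for $d=1$. The proof combines a local-global principle in every dimension with a local computation that allows defect.
\end{abstract}

\maketitle

\section{Introduction}

Springer's theorem computes the $u$-invariant of a nondyadic complete discretely valued field from that of its residue field. Harbater, Hartmann and Krashen (\cite{HHK}) proved the corresponding statement for function fields of curves over such a field. Their theorem has two restrictions: there is only one variable, and the residue characteristic is not $2$. In this paper we remove both together, for all base fields of characteristic unequal to $2$. Most notably, we obtain an exact formula in mixed characteristic $(0,2)$, for every residue field and any number of variables.

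As in \cite{HHK}, the upper bound comes from a local-global principle and local computations. The local-global principle, however, is not obtained by patching fields. We glue approximate zeros of a form over a compact space of valuations, and then correct the result by Hensel's Lemma on a suitable projective model. The use of Berkovich spaces for such questions goes back to Mehmeti (\cite{Meh}). No resolution of singularities is needed.

\subsection{Results on the $u$-invariant}

\begin{dfn}
The \textit{$u$-invariant} $u(k)$ of a field $k$ is the supremum of the dimensions of anisotropic quadratic forms over $k$. In characteristic $2$ we allow singular forms; this invariant is often denoted by $\hat u(k)$. For $d\ge 0$, we let $u_d(k)$ be the supremum of $u(E)$ over all finitely generated extensions $E/k$ of transcendence degree $d$.
\end{dfn}

The strong $u$-invariant of \cite{HHK} is $u_s(k)=u_1(k)/2$, by Lemma~\ref{lower}. Our main result is:

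\begin{thm*}[Theorem~\ref{main}]
Let $T$ be an excellent henselian (for example, complete) discrete valuation ring whose fraction field $K$ has characteristic unequal to $2$, and let $k$ be its residue field, of any characteristic. Then $u_d(K)=2u_d(k)$ for all $d\ge0$.
\end{thm*}

The case $d=1$, $\cha k\ne2$ is \cite{HHK}, Theorem~4.10 and Corollary~4.12, which generalize the theorem of Parimala and Suresh on nondyadic $p$-adic curves (\cite{PS10}). It was extended to real fields by Scheiderer (\cite{Sch}), and to other value groups by Mehmeti (\cite{Meh}) and by Becher, Daans and Mehmeti (\cite{BDM}), always with $d=1$ and $\cha k\neq2$. For finite $k$ and all $d$, the theorem is due to Leep (\cite{Leep}), building on work of Heath-Brown (\cite{HB}).

Now suppose that $\cha K=0$ and $\cha k=2$. Complete fields of this kind were studied in \cite{MMW}. For a function field $F$ in one variable over $K$, Parimala and Suresh proved that $u(F)\le8$ if $k$ is perfect, and conjectured that $u(F)\le 8[k:k^2]$ in general (\cite{PS14}; see \cite{BDM} for another proof in the perfect case). They later showed that $u(F)$ is finite if $[k:k^2]$ is (\cite{PS15}). Our theorem implies that
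\[2^{d+1}[k:k^2]\le u(F)\le 2^{d+2}[k:k^2]\]
for every function field $F$ in $d$ variables over $K$, and both bounds are attained (Corollaries~\ref{dyadic} and~\ref{sharp}). The theorem is more precise than these inequalities, since it determines $u_d(K)$ for each $k$. We do not settle the case $\cha K=2$; see Remark~\ref{char2}.

\subsection{A local-global principle}

For a finitely generated extension $F/K$, let $\Omega_F$ be the set of nontrivial real valuations of $F$ that are nonnegative on $T$. Write $F_v$ for the completion at $v$, and $i_W$ for the Witt index.

\begin{thm*}[Corollary~\ref{witt}]
Let $T$ be as above, with $k$ infinite, and let $F/K$ have transcendence degree $d\ge1$. A regular form $q$ over $F$ of dimension at least $2^{d+1}+2d+2$ is isotropic if $i_W(q_{F_v})\ge 2d+1$ for all $v\in\Omega_F$.
\end{thm*}

The main theorem needs a finer version (Theorem~\ref{lgp}), in which $q$ is only required to be isotropic over the fields $F_v$, and the condition on the Witt index is imposed on the proper subvarieties of an affine model. For $d=1$, stronger statements are known (\cite{HHK}, \cite{CPS}, \cite{Meh}).

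\subsection{Organization of the manuscript}

Section~\ref{lifting} gives a criterion for lifting an approximate zero of a quadratic form on a projective $T$-scheme. Only its last statement, Theorem~\ref{lift}, is used later. In Section~\ref{approx} we construct approximate zeros to which this criterion applies, and deduce the local-global principle. Section~\ref{quadratic} contains the local computations, the main theorem and its consequences. For generalities on quadratic forms we refer to \cite{EKM}.

\section{Lifting of vectors}\label{lifting}

To lift a zero of a quadratic form by Hensel's Lemma, we need the derivative of the form to be surjective on global sections. In this section we show that this holds for a general vector in a sufficiently large isotropic sheaf.

Throughout the section $k$ is an infinite field, and ``general'' means ``in a nonempty Zariski open set''. We put $\rho(0)=1$ and $\rho(j)=2^j+1$ for $j\ge1$. The first lemma uses compressions, a standard device in the study of sumsets (see e.g.\ \cite{BL}).

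\begin{lem}\label{square}
Let $S=k[x_0,\dots,x_j]$, and let $V\subseteq S_N$ be a subspace of codimension $h$. Then the span $V^2\subseteq S_{2N}$ of the products of elements of $V$ has codimension at most $2^jh$.
\end{lem}

\begin{proof}
Passing to initial monomials, we may assume that $V$ is spanned by a set $M$ of monomials. Fix $i<i'$, and partition the monomials of each degree into strings along which only the exponents of $x_i$ and $x_{i'}$ vary. In each string, replace the members of $M$ by the same number of monomials with the largest exponents of $x_i$. This does not increase $|MM|$. Indeed, nonempty sets of $r$ and $s$ monomials in two strings have at least $r+s-1$ products, all in one string; after the replacement, their products are the first $r+s-1$ members of that string. After finitely many such steps, $M$ is stable under replacing a variable by one of smaller index.

Write a monomial of degree $2N$ as $x_{i_1}\cdots x_{i_{2N}}$ with $i_1\le\dots\le i_{2N}$, and let $\mu=x_{i_2}x_{i_4}\cdots x_{i_{2N}}$. If $\mu\in M$, then the complementary factor lies in $M$ by stability, so the monomial lies in $MM$. If $p_l$ of the indices $i_1,\dots,i_{2N}$ are at most $l$, then $\mu$ determines $\lfloor p_l/2\rfloor$ for $0\le l<j$. So at most $2^j$ monomials yield the same $\mu$, and the assertion follows.
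\end{proof}

The next lemma is a variant of a theorem of Fr\"oberg, Ottaviani and Shapiro (\cite{FOS}), who showed that $2^j$ general complex forms of degree $N$ generate all forms of degree $2N$. The tangent space count in the proof is modeled on \cite{HB}.

\begin{lem}\label{general}
Let $S=k[x_0,\dots,x_j]$ and $c\ge0$. For all large $N$, the ideal generated by $\rho(j)$ general forms of degree $N$ contains $S_{2N-c}$.
\end{lem}

\begin{proof}
We may assume that $j\ge1$ and that $k$ is algebraically closed. For a homogeneous ideal $J$ we have
\begin{equation}\label{growth}
(a+1)\dim (S/J)_{a+1}\le (a+j+1)\dim (S/J)_a .
\end{equation}
To see this, reduce to a monomial ideal, and count the pairs $(\mu,i)$ with $\mu\notin J$ a monomial of degree $a+1$, weighted by the exponent of $x_i$ in $\mu$. The total weight is the left side, and each monomial $\mu/x_i\notin J$ accounts for weight at most $a+j+1$.

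A nonzero linear form $\lambda$ on $S_{2N-c}$ defines a pairing between $S_N$ and $S_{N-c}$. Let $\Lambda_h$ be the set of $\lambda$ for which this pairing has rank $h\ge1$. For $\lambda\in\Lambda_h$, let $I\subseteq S_N$ and $V\subseteq S_{N-c}$ be the two kernels. Both have codimension $h$, and $S_cV\subseteq I$. By the usual description of tangent spaces to matrices of fixed rank, every tangent vector to $\Lambda_h$ at $\lambda$ vanishes on $IV\supseteq S_cV^2$. By Lemma~\ref{square} and (\ref{growth}), the codimension of $S_cV^2$ is at most
\[2^jh\Bigl(1+\frac{j}{2N-2c+1}\Bigr)^c,\]
which is at most $\rho(j)h$ if $N$ is large in terms of $j$ and $c$. So $\dim\Lambda_h\le\rho(j)h$.

The tuples in $S_N^{\rho(j)}$ whose ideal is annihilated by $\lambda$ are those in $I^{\rho(j)}$, a subspace of codimension $\rho(j)h$ that depends only on the line through $\lambda$. Hence the union of these subspaces, over all $h$ and $\lambda$, has positive codimension.
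\end{proof}

\begin{prop}\label{matrix}
Let $S$ be a graded $k$-algebra generated by finitely many elements of degree one. Let $B$ be a matrix with $m$ rows and entries in $S_e$, whose rank at each $x\in\Proj S$ is at least $\rho(\dim\ov{\{x\}})$. Let $c\ge0$. Then for all large $N$ and a general row vector $u\in S_N^m$, the ideal $(uB)$ generated by the entries of $uB$ contains $S_{2N-c}$.
\end{prop}

\begin{proof}
By noetherian induction we may assume the result, for all $c$, for the proper graded quotients of $S$. The module $S$ has a finite filtration whose quotients are shifts of rings $S/\mf p$ with $\mf p$ a homogeneous prime. So the result follows if $S$ is not a domain. It is trivial if $S=k$. Thus assume that $S$ is a domain, and let $j=\dim\Proj S\ge0$.

We claim that for a general $\rho(j)\times m$ matrix $P$ over $k$, the matrix $PB$ also satisfies the hypothesis. Let $Z$ be a nonempty locus on which $B$ has a given rank $r$, and let $i'=\dim Z$. Then $r\ge\rho(i')$. For $i\le i'$ and a geometric point $x$ of $Z$, the matrices $P$ for which $PB$ has rank less than $\rho(i)$ at $x$ form a set of codimension
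\[(r-\rho(i)+1)(\rho(j)-\rho(i)+1)\ge\rho(i')-\rho(i)+1>i'-i.\]
So for general $P$, this drop in rank occurs on a subset of $Z$ of dimension less than $i$. This proves the claim.

The conclusion is an open condition on $u$, so we may replace $B$ by $PB$ and assume that $m=\rho(j)$. Let $\Delta\neq0$ be an $m\times m$ minor of $B$. By Cramer's rule, $(uB)\supseteq\Delta\cdot(u)$. The ring $S$ is finite over a polynomial subring generated by $j+1$ linear forms. So Lemma~\ref{general} shows that $(u)\supseteq S_{2N-c-\deg\Delta}$ for some $u$, and hence for general $u$, if $N$ is large. By induction, $(uB)+(\Delta)\supseteq S_{2N-c}$ for general $u$. Together these inclusions give the result.
\end{proof}

\begin{thm}[Lifting]\label{lift}
Let $T$ be a henselian discrete valuation ring with uniformizer $t$ and infinite residue field $k$. Let $\mc X$ be an integral projective flat $T$-scheme of relative dimension $d\ge1$ with function field $F$, and let $q$ be a quadratic form on $F^n$ with polar form $b$. Let $\mc P,\mc A$ be coherent subsheaves of the constant sheaf $F^n$ such that
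\[q(\mc P)\subseteq t\mc O,\qquad q(\mc A)\subseteq\mc O,\qquad b(\mc P,\mc A)\subseteq\mc O.\]
Suppose that the induced pairing between the fibers of $\mc P$ and $\mc A$ is nonzero at every closed point, and has rank at least $2^d+1$ at all but finitely many closed points. Then $q$ is isotropic.
\end{thm}

\begin{proof}
Let $R$ be a homogeneous coordinate ring of $\mc X$, and let $S=R/tR$. Choose $e$ so large that $R_{2e}=H^0(\mc X,\mc O(2e))$ and that $\mc P(e)$ and $\mc A(e)$ are generated by global sections $p_i$ and $w_j$. Let $B$ be the reduction of the matrix $(b(p_i,w_j))$ modulo $t$. The closure of a nonclosed point of $\Proj S$ contains infinitely many closed points, so $B$ has rank at least $2^d+1$ there. Hence Proposition~\ref{matrix} applies. It gives $N$ and $s=\sum u_ip_i$, with $u_i\in R_N$, such that the map sending $(v_j)$ to $b(s,\sum v_jw_j)\in R_{2N+2e}$, for $v_j\in R_N$, is surjective modulo $t$.

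Put $v=\sum v_jw_j$. The equation $q(s+tv)=0$ is equivalent to
\[t^{-1}q(s)+b(s,v)+tq(v)=0 .\]
This is a finite system of polynomial equations over $T$ in the coefficients of the $v_j$. Modulo $t$ it is affine linear, with surjective linear part. So it has a solution by Hensel's Lemma. Finally $s+tv\ne0$, since $b(s+tv,w_j)\equiv b(s,w_j)$ modulo $t$, and these elements are not all zero modulo $t$.
\end{proof}

\section{Approximation and a local-global principle}\label{approx}

In this section we construct the sheaves needed in Theorem~\ref{lift}. We divide a space of valuations into the part where a splitting field of $q$ embeds in the completion, and its complement $\Sigma$. On the first part there are many approximate zeros (Proposition~\ref{cells}). On $\Sigma$ we find just one (Proposition~\ref{single}). This is enough, because $\Sigma$ can be contracted to finitely many points of a model.

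\begin{notn}\label{notation}
Let $T$ be an excellent henselian discrete valuation ring with uniformizer $t$, infinite residue field $k$, and fraction field $K$ of characteristic unequal to $2$. Let $F/K$ be finitely generated of transcendence degree $d\ge1$. Let $q=\langle a_1,\dots,a_n\rangle$ be an \textit{anisotropic} form over $F$ with $n\ge5$, and let $b(x,x')=\sum 2a_ix_ix_i'$ be its polar form. Let $f$ be the minimal polynomial of a primitive element of the extension of $F$ generated by the square roots of the elements $-a_{2i-1}a_{2i}$. Thus $\deg f\ge2$.

Fix a finite set $\Gamma_0\subset F^\times$ that contains $1$, $1/t$, $1/2$ and all $a_i$ and $1/(2a_i)$. We require that $A=T[\Gamma_0]$ have fraction field $F$, that $f$ lie in $A[X]$ and have invertible discriminant, and that the above square roots lie in $A[X]/(f)$.

Let $Y$ be the set of maps $y:A\to\mathbb R\cup\{\infty\}$ that are nonnegative on $T$ and satisfy
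\[y(0)=\infty,\quad y(gh)=y(g)+y(h),\quad y(g+h)\ge\min(y(g),y(h)),\]
together with $y(\Gamma_0)=-1$. Here and below, the value of $y$ on a finite set or on a vector is the minimum of its values on the elements or coordinates. Each element of $A$ is bounded below on $Y$. So $Y$ is compact and Hausdorff in the topology of pointwise convergence.

The \textit{kernel} of $y$ is the prime ideal $y^{-1}(\infty)$, and its elements are said to \textit{vanish} at $y$. Let $H_y$ be the completion of the residue field of this prime. For $C\subseteq Y$ closed, let $A_C\subseteq F$ be the ring obtained from $A$ by inverting the nonzero elements that vanish nowhere on $C$. Finally, let $\Sigma$ be the set of $y$ such that $f$ has no root in $H_y$. For $y\notin\Sigma$, the Witt index of $q$ over $H_y$ is $\lfloor n/2\rfloor$.
\end{notn}

If $Z$ is a smooth $A$-scheme, then the set of $y$ with $Z(H_y)\ne\varnothing$ is open. Indeed, a point over $H_y$ can be approximated by a tuple of fractions of elements of $A$ to which Newton's method applies. The condition for this is a finite set of strict inequalities, so it persists near $y$. In particular $\Sigma$ is closed, and the set where $q$ has Witt index at least a given number is open.

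By the choice of $\Gamma_0$, both $y(t)$ and $y(2)$ lie in $[0,1]$, and
\begin{equation}\label{bounds}
y(q(x))\ge2y(x)-1,\qquad y(b(x,x'))\ge y(x)+y(x')-1 .
\end{equation}

\begin{dfn}
Let $\lambda>0$. Vectors $x,x'$ are \textit{$\lambda$-orthogonal at $y$} if $y(b(x,x'))>y(x)+y(x')+\lambda$. A vector is \textit{$\lambda$-isotropic at $y$} if it is $\lambda$-orthogonal to itself. Vectors $x_1,\dots,x_r$ are \textit{independent at $y$} if $y(x_1\wedge\dots\wedge x_r)<\sum y(x_i)+1$.
\end{dfn}

These conditions imply that the vectors are nonzero at $y$. They are unchanged by rescaling the vectors, and are open in $y$ and in the vectors. Taking the exterior product with all but one of the $x_i$ shows that independent vectors satisfy
\begin{equation}\label{indep}
y\Bigl(\sum c_ix_i\Bigr)\le\min_i y(c_ix_i)+1 .
\end{equation}

Our first tool is a version of Lang's normic forms (\cite{Lang}). We use it to produce functions on $\Sigma$, as in the theory of holomorphy rings (\cite{Roq}).

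\begin{lem}\label{normic}
For each $r\ge1$ there are a form $\Phi\in A[X_1,\dots,X_r]$ of some degree $m\ge1$, with no nontrivial zero over $F$, and a constant $c$, such that for $z\in H_y^r$,
\[y(\Phi(z))\ge m\,y(z)-c\ \text{ if }y\in Y,\qquad y(\Phi(z))\le m\,y(z)+c\ \text{ if }y\in\Sigma .\]
\end{lem}

\begin{proof}
The first inequality holds for any form over $A$. Let $\omega_i$ be the roots of $f$ in an algebraic closure of $H_y$. Since the coefficients of $f$ and the inverse of its discriminant lie in $A$, there is a constant $c'\ge0$, independent of $y$, with $y(\omega_i)\ge-c'$ and $y(\omega_i-\omega_j)\le c'$ for $i\ne j$. If $y\in\Sigma$ and $\xi\in H_y$, Krasner's Lemma gives $y(\xi-\omega_i)\le c'$. Also $y(\xi-\omega_i)=y(\xi)$ if $y(\xi)<-c'$. Hence $y(\xi-\omega_i)\le\min(y(\xi),0)+2c'$. So the homogenization $f(X_1,X_2)$ of $f$ works for $r=2$. If $\Phi$ works for $r$, then $f(\Phi,X_{r+1}^m)$ works for $r+1$.
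\end{proof}

Call a finite set $\Gamma\subset A\smallsetminus\{0\}$ \textit{admissible} if it generates the unit ideal. The product $\Gamma\Gamma'=\{cc':c\in\Gamma,\ c'\in\Gamma'\}$ of admissible sets is admissible. A \textit{model function} is a function on $Y$ of the form $y(\Gamma)-y(\Gamma')$ with $\Gamma,\Gamma'$ admissible (compare \cite{BFJ}). Model functions are continuous and real valued, and they form a group that is closed under $\min$ and $\max$. This group contains the integer constants. For $g\in A$ and $j\in\mathbb N$ it contains $\min(y(g),j)=y(g\Gamma_0^j\cup\{1\})+j$.

\begin{lem}\label{separate}
Let $C,C'$ be disjoint closed subsets of $Y$.
\begin{enumerate}
\item[(a)] There is a nonnegative model function that is zero on $C$ and exceeds any prescribed constant on $C'$.
\item[(b)] If $C\subseteq\Sigma$, there are a nonzero $g\in A$ and an admissible set $\Gamma$ with $y(g)<y(\Gamma)$ on $C$ and $y(g)>y(\Gamma)$ on $C'$.
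\item[(c)] If $C,C'\subseteq\Sigma$, there is $\phi\in A_\Sigma^\times$ with $y(\phi)<0$ on $C$ and $y(\phi)>0$ on $C'$.
\end{enumerate}
\end{lem}

\begin{proof}
Model functions separate points. By the lattice form of the Stone--Weierstrass theorem, their rational multiples are dense among the continuous functions on $Y$. So some model function $\varphi=y(\Gamma')-y(\Gamma'')$ is negative on $C$ and positive on $C'$. For (a), take $\max(0,j\varphi)$ with $j$ large.

List each of $\Gamma',\Gamma''$ with $r$ entries, allowing repetitions. Let $g$ and $g'$ be the values of the form $\Phi$ of Lemma~\ref{normic} on the $j$-th powers of the entries of $\Gamma'$ and of $\Gamma''$. Let $\Gamma$ consist of the $mj$-th powers of the elements of $\Gamma''$. Then $y(g)-y(\Gamma)$ is at least $mj\varphi-c$ on $Y$ and at most $mj\varphi+c$ on $\Sigma$. Also $|y(g/g')-mj\varphi|\le2c$ on $\Sigma$. For large $j$ this gives (b), and (c) with $\phi=g/g'$.
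\end{proof}

\begin{lem}\label{newton}
There are constants $c_0,\lambda_0>0$ with the following property. Let $C\subseteq\Sigma$ be closed, and let $0\neq x\in A_C^n$ be $\lambda_0$-isotropic on $C$. Then there is a subspace $\Pi\subset F^n$ of dimension at most $2$ that contains, for every $\lambda$, vectors $x',w'\in A_C^n$ such that $b(x',w')=1$, the vector $x'$ is $\lambda$-isotropic on $C$, and
\[y(x')=y(x),\qquad y(w')\ge-y(x)-c_0\qquad(y\in C).\]
\end{lem}

\begin{proof}
Take $\Phi$ as in Lemma~\ref{normic} with $r=n$, and write $\Phi=\sum X_i\Phi_i$ with $\Phi_i$ homogeneous over $A$. Let $w$ have coordinates $\Phi_i(x)/(2a_i\Phi(x))$. Then $w\in A_C^n$, $b(x,w)=1$, and $y(w)\ge-y(x)-c_0$ on $C$, for a constant $c_0>0$ that depends only on the $\Phi_i$. Let $\lambda_0=2c_0+3$ and $z=q(x)q(w)$. By (\ref{bounds}), we have $y(z)>1$ and $y(q(x)w)>y(x)$ on $C$. Put
\[x_1=x-q(x)w,\qquad w_1=w/(1-2z).\]
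Then $b(x_1,w_1)=1$ and $q(x_1)=zq(x)$, while $y(x_1)=y(x)$ and $y(w_1)=y(w)$ on $C$. So $x_1$ is $(\lambda_0+1)$-isotropic on $C$. Iterate, and let $\Pi$ be the span of $x$ and $w$.
\end{proof}

We first glue approximate zeros along closed sets that miss all proper subvarieties. Here isotropy alone suffices.

\begin{lem}\label{thin}
Let $\Sigma_0\subseteq\Sigma$ be closed. Suppose that every $y\in\Sigma_0$ has kernel zero and that $q$ is isotropic over $H_y$. Then for every $\lambda$, some nonzero vector in $A^n$ is $\lambda$-isotropic on $\Sigma_0$.
\end{lem}

\begin{proof}
Here $A_C=F$ for every closed $C\subseteq\Sigma_0$, and $y(c)$ is bounded on $\Sigma_0$ for each $c\in F^\times$. Call $C$ \textit{good} if some nonzero vector in $F^n$ is $\lambda_0$-isotropic on $C$. Each point is good, and each good set has a good closed neighborhood in $\Sigma_0$. By compactness and Lemma~\ref{newton}, it suffices to show that the union of two good sets $C,C'$ is good.

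Let $U,U'$ be good closed neighborhoods of $C,C'$, and let $\Pi,\Pi'$ be the subspaces given by Lemma~\ref{newton} for $U,U'$. An isometry of $q$ changes $y(x)$ by a bounded amount on $\Sigma_0$. So the image of $\Pi'$ under an isometry still contains a vector that is $\lambda$-isotropic on $U'$, for every $\lambda$. If $\Pi\cap\Pi'\ne0$, choose a vector outside $\Pi+\Pi'$ that is not orthogonal to $\Pi\cap\Pi'$. Applying the corresponding reflection to $\Pi'$ makes the intersection smaller. Thus we may assume that $\Pi\cap\Pi'=0$.

As $n\ge5$, there is a nonzero vector $z$ orthogonal to $\Pi+\Pi'$. As $q$ is anisotropic, $q(z)\neq0$ and the sum $\Pi+\Pi'+Fz$ is direct. Hence there is a constant $\kappa$ such that
\[y(p+p'+p'')\le\min(y(p),y(p'))+\kappa\]
for all $y\in\Sigma_0$, $p\in\Pi$, $p'\in\Pi'$ and $p''\in Fz$. Choose $\lambda>\lambda_0+2\kappa+1$, and choose nonzero vectors $x\in\Pi$ and $x'\in\Pi'$ that are $\lambda$-isotropic on $U$ and $U'$ respectively. Let $\beta=b(x,x')$. For $\phi\in F^\times$ define
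\[(p,p',p'')=\begin{cases}(\phi^2q(z)x,\ -\beta x',\ \beta\phi z)&\text{if }\beta\ne0,\\ (\phi^2x,\ x',\ 0)&\text{if }\beta=0.\end{cases}\]
In both cases, $s=p+p'+p''$ satisfies $q(s)=q(p)+q(p')$.

The closed sets $D=(C\cup C')\smallsetminus\operatorname{int}U'$ and $D'=(C\cup C')\smallsetminus\operatorname{int}U$ are disjoint. Taking for $\phi$ a high power of a function as in Lemma~\ref{separate}(c), we may assume that $y(p')>y(p)+\lambda$ on $D$ and $y(p)>y(p')+\lambda$ on $D'$. Let $y\in C\cup C'$ and $\mu=\min(y(p),y(p'))$. Then $y(q(p))\ge2\mu+\lambda-1$: on $U$ by the choice of $x$, and on $D'$ by (\ref{bounds}). The same holds for $p'$. Thus $y(q(s))\ge2y(s)+\lambda-1-2\kappa$, and $s$ is $\lambda_0$-isotropic on $C\cup C'$.
\end{proof}

On more general sets we glue by means of orthogonal families, using the following local statement.

\begin{lem}\label{exchange}
Given $\lambda>0$ and $r\ge0$, there is $\lambda'\ge\lambda$ with the following property for every $y\in Y$. Suppose that $i_W(q_{H_y})\ge i$, and that $x_1,\dots,x_r\in H_y^n$ are $\lambda'$-isotropic and pairwise $\lambda'$-orthogonal. Then there is a totally isotropic subspace of $H_y^n$ of dimension $i$ whose nonzero vectors are $\lambda$-orthogonal to all the $x_j$.
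\end{lem}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Choose $\lambda'\ge2\lambda+4$ large enough for the pair $(2\lambda+1,r-1)$. Thus there is a totally isotropic $P$ of dimension $i$ whose nonzero vectors are $(2\lambda+1)$-orthogonal to $x_1,\dots,x_{r-1}$. Rescale so that all $y(x_j)=0$. Some multiple $w$ of a standard basis vector has $b(x_r,w)=1$ and $y(w)\ge-1$. Hensel's Lemma, applied to $q(x_r+\xi w)$, gives a vector $x$ with $q(x)=0$ and $y(x-x_r)>\lambda'-2$.

If all nonzero vectors of $P$ are $\lambda$-orthogonal to $x$, then $P$ has the required property. Otherwise there is $p_0\in P$ with $y(p_0)=0$ and $y(b(p_0,x))\le\lambda$. Then $P'=(P\cap x^\perp)\oplus H_yx$ is totally isotropic of dimension $i$. Let $p'=p+cx\in P'$, with $p\in P\cap x^\perp$ and $y(p')=0$. Since $b(p_0,p')=c\,b(p_0,x)$, both $y(c)$ and $y(p)$ are at least $-\lambda-1$. For $j<r$ it follows that
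\[y(b(p',x_j))>\min(2\lambda+1,\lambda'-3)-\lambda-1=\lambda .\]
Also $b(p',x)=0$, so $y(b(p',x_r))>\lambda'-3\geq\lambda$. Hence $P'$ has the required property.
\end{proof}

The coverings in the next result are of the kind introduced by Ostrand (\cite{Ost}).

\begin{prop}\label{cells}
Given $\lambda>0$ and integers $\rho,m\ge1$, there is $\lambda'$ with the following property. Let $W\subseteq Y$ be a closed set on which $i_W(q_{H_y})\ge\rho+d$. Let $C\subseteq O\subseteq Y$ with $C$ closed and $O$ open, and let $x_0\in A^n$ be $\lambda'$-isotropic on $O$. Then there is a finite family of open sets $O_\alpha$ and vectors $x_\alpha\in A^n$, which includes the given $x_0$ and has $C\subseteq O_0\subseteq\ov{O_0}\subseteq O$, such that:
\begin{enumerate}
\item[(a)] The sets $O_\alpha$ are divided into $m$ layers, each consisting of disjoint sets. Every point of $W$ is covered by at least $m-d$ layers.
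\item[(b)] For each $y\in Y$, the vectors $x_\alpha$ with $y\in O_\alpha$ are $\lambda$-isotropic and pairwise $\lambda$-orthogonal at $y$, and any $\rho$ or fewer of them are independent at $y$.
\end{enumerate}
\end{prop}

\begin{proof}
Call a finite family of open sets $G\subseteq Y$ \textit{generic} if there are disjoint finite sets $R_G\subset\mathbb R\smallsetminus\{1\}$, whose union together with $1$ is linearly independent over $\mathbb Q$, such that the value group of each boundary point of $G$ meets $R_G$. The value group of any $y\in Y$ contains $1$, and has rational rank at most $d+1$ by Abhyankar's inequality. So \textit{each point lies on the boundary of at most $d$ members of a generic family}.

Given a closed set inside an open set, we can enlarge a generic family by a set $G$ that contains the former and has closure in the latter. Namely, take a finite union of finite intersections of sets $\{y(g)<r\}$ and $\{y(g)>r\}$, and move the numbers $r$ slightly.

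Let $\lambda_m=\lambda$. Let $\lambda_{j-1}$ be a number given by Lemma~\ref{exchange} for $\lambda_j$ and all $r\le m$, and put $\lambda'=\lambda_1$. We construct the layers in turn. Layer $j$ will have the form
\[O_{j,i}=G_{j,i}\smallsetminus\bigcup_{i'<i}\ov{G_{j,i'}},\]
where the sets $G_{j,i}$ cover $W$ for each $j$, and all of them together form a generic family. A point of $W$ that is not covered by layer $j$ lies on the boundary of some $G_{j,i}$. This gives (a).

Call $x_\alpha$ a \textit{branch} at $y$ if $y\in\ov{O_\alpha}$. If layer $j$ has $r$ branches at $y$, then $y$ lies on the boundaries of the first $r-1$ of the corresponding sets $G_{j,i}$. So if we select one branch at $y$ from each layer that has one, at most $d$ branches remain. We will ensure the following after $j$ layers: at each $y\in Y$, any branches taken from distinct layers are $\lambda_j$-isotropic and pairwise $\lambda_j$-orthogonal, and any $\rho$ or fewer of them are independent. This gives (b).

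Suppose that $j-1\ge0$ layers have been constructed, and let $y\in W$. Select branches at $y$ as above. Lemma~\ref{exchange} gives a totally isotropic subspace of dimension $\rho+d$ whose nonzero vectors are $\lambda_j$-orthogonal to the selected branches. The vectors in it that are orthogonal to the remaining branches form a subspace $P$ of dimension at least $\rho$.

Subspaces of $H_y^n$ reduce to subspaces of the same dimension over the residue field of $H_y$. This field is infinite, since it contains $k$ or $K$. So there is $x\in P$ with $y(x)=0$ whose reduction lies outside the reductions of all the subspaces spanned by at most $\rho-1$ branches. Adjoining $x$ to an independent family of at most $\rho-1$ branches keeps it independent. After approximating $x$ and clearing denominators, we obtain a vector in $A^n$ that is $\lambda_j$-isotropic, is $\lambda_j$-orthogonal to every branch at $y$, and has the same independence property.

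These conditions hold on an open neighborhood of $y$, which we may take to meet only those earlier sets $\ov{O_\alpha}$ that contain $y$. Cover $W$ by finitely many sets $G_{j,i}$, each with closure in such a neighborhood, keeping the family generic. Assign to $O_{j,i}$ the corresponding vector. When $j=1$, we begin the list with an additional set $G_{1,0}=O_0$ such that $C\subseteq O_0\subseteq\ov{O_0}\subseteq O$, and assign $x_0$ to it. This completes the construction.
\end{proof}

By compactness, we can then choose closed sets $C_\alpha\subseteq O_\alpha$ such that $C\subseteq C_0$ and each point of $W$ lies in at least $m-d$ of them.

\begin{prop}\label{single}
Suppose that $n\ge4d+2$, that $q$ is isotropic over $F_v$ for all $v\in\Omega_F$, and that $i_W(q_{H_y})\ge2d+1$ whenever $y$ has nonzero kernel. Then some nonzero vector in $A_\Sigma^n$ is $\lambda_0$-isotropic on $\Sigma$.
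\end{prop}

\begin{proof}
Let $\Sigma_0$ be the closed set where $i_W(q_{H_y})\le2d$. It lies in $\Sigma$ and satisfies the hypotheses of Lemma~\ref{thin}. Let $\lambda'$ be given by Proposition~\ref{cells} for $\lambda=\lambda_0+2$ and $\rho=m=d+1$. By Lemma~\ref{thin}, some $x_0\in A^n$ is $\lambda'$-isotropic on an open set $O\supseteq\Sigma_0$. Let $C\subseteq O$ be a closed neighborhood of $\Sigma_0$, and apply Proposition~\ref{cells} with $W=Y\smallsetminus\operatorname{int}C$. The resulting closed sets $C_\alpha$ cover $Y$. At each $y$ there are at most $d+1$ vectors $x_\alpha$ with $y\in O_\alpha$, so they are independent.

By Lemma~\ref{separate}(c), choose $\phi_\alpha\in A_\Sigma^\times$ with negative values on $\Sigma\cap C_\alpha$ and positive values on $\Sigma\smallsetminus O_\alpha$. Let $x=\sum\phi_\alpha^jx_\alpha$. For $y\in\Sigma$, let $\mu$ be the least value of a term with $y\in O_\alpha$. Then $\mu$ is bounded above independently of $y$ and $j$. The values of the other terms tend to infinity uniformly with $j$, so for large $j$ they exceed $\mu+\lambda+1$. Hence $y(x)\le\mu+1$ by (\ref{indep}), and $y(b(x,x))>2\mu+\lambda$. So $x$ is $\lambda_0$-isotropic on $\Sigma$. (If $\Sigma$ is empty, any nonzero vector will do.)
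\end{proof}

\begin{thm}[Local-global principle]\label{lgp}
Let $T$ and $F$ be as in Notation~\ref{notation}, and let $q=\langle a_1,\dots,a_n\rangle$ be a regular form over $F$ with $n\ge2^{d+1}+2d+2$. Suppose that:
\begin{enumerate}
\item[(a)] $q$ is isotropic over $F_v$ for every $v\in\Omega_F$; and
\item[(b)] there is a finitely generated $K$-algebra $A$ with fraction field $F$, containing the $a_i^{\pm1}$, such that $q$ has Witt index at least $2d+1$ over the residue field of every nonzero prime of $A$.
\end{enumerate}
Then $q$ is isotropic.
\end{thm}

\begin{proof}
Suppose not. After inverting an element of $A$, we are in the situation of Notation~\ref{notation}, and Proposition~\ref{single} applies. Let $\rho=2^d+1$ and $m=\rho+d$. Outside $\Sigma$, the Witt index of $q$ is $\lfloor n/2\rfloor\ge\rho+d$.

\smallskip
\textit{The vectors.} Take $x$ as in Proposition~\ref{single}. Multiplying it by a power of a function as in Lemma~\ref{separate}(c), we may assume that $-l<y(x)<-5-c_0$ on $\Sigma$, for some $l>5$. Let $\lambda=2l+2$, and let $\lambda'$ be given by Proposition~\ref{cells} for $\lambda,\rho,m$. By Lemma~\ref{newton}, there are $x_*,w_*\in A_\Sigma^n$ with $b(x_*,w_*)=1$ such that on $\Sigma$,
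\begin{equation}\label{star}
x_*\text{ is $\lambda'$-isotropic},\qquad -l<y(x_*)<-4,\qquad y(w_*)>5 .
\end{equation}
Let $h\in A$ be a common denominator for $x_*$ and $w_*$ that vanishes nowhere on $\Sigma$, and put $x_0=hx_*$. Choose an open set $O\supseteq\Sigma$ on which $h$ does not vanish and (\ref{star}) holds.

By Lemma~\ref{separate}(b), there are $g$ and $\Gamma$ such that the continuous function $\theta=y(\Gamma)-y(g)$, with values in $[-\infty,\infty)$, is positive on $\Sigma$ and negative outside $O$. Choose $\varepsilon>0$ with $\theta>\varepsilon$ on $\Sigma$. Apply Proposition~\ref{cells} to
\[C=\{\theta\ge0\}\subseteq O,\qquad W=\{\theta\le\varepsilon\}\subseteq Y\smallsetminus\Sigma .\]
We obtain vectors $x_\alpha$ and sets $C_\alpha\subseteq O_\alpha$, with $C\subseteq C_0$, such that each point of $W$ lies in at least $\rho$ of the $C_\alpha$.

Choose an integer $j\geq0$ that bounds $y(h)$ on $\ov{O_0}$ and each $y(x_\alpha)$ on $C_\alpha$. Define model functions
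\[\varphi_0=\chi_0-\min(y(h),j),\qquad \varphi_\alpha=\chi_\alpha-\min(y(x_\alpha),j)-4\quad(\alpha\ne0),\]
where $\chi_\alpha\ge0$ is zero on $C_\alpha$ and large outside $O_\alpha$ (Lemma~\ref{separate}(a)). Put $\nu_\alpha=\varphi_\alpha+y(x_\alpha)$. If the $\chi_\alpha$ are large enough, then
\[\nu_\alpha\le-4\text{ on }C_\alpha,\qquad \nu_\alpha\ge l+3\text{ outside }O_\alpha,\qquad\nu_\alpha\ge-l\text{ on }Y .\]
For $\alpha\ne0$ we even have $\nu_\alpha\ge-4$ on $Y$. Using $\lambda$-orthogonality on $O_\alpha\cap O_\beta$ and (\ref{bounds}) elsewhere, we find that for all $\alpha,\beta$ and all $y\in Y$,
\begin{equation}\label{small}
\varphi_\alpha(y)+\varphi_\beta(y)+y(b(x_\alpha,x_\beta))\ge2 .
\end{equation}

\smallskip
\textit{The models.} Write $\varphi_\alpha=y(\Gamma_\alpha)-y(\Gamma')$ with a common admissible set $\Gamma'$. Let $\Xi$ consist of the vectors $cx_\alpha$ with $c\in\Gamma_\alpha$, together with the multiples of the standard basis vectors by the elements of $\Gamma'\Gamma_0^2$. The set $\Gamma''$ of nonzero $n\times n$ minors formed from $\Xi$ is admissible. Let
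\[\Gamma_1=\Gamma_0^i\,\Gamma'\,\Gamma''\prod_\alpha\Gamma_\alpha ,\]
with $i\ge1$ so large that $y(\Gamma_1)\le0$ on $Y$. Choose $N\geq1$ with $N\varepsilon+y(\Gamma_1)>0$ on $Y$, and put $\Delta=\Gamma^N\Gamma_1$.

Let $\mc X$ be the normalization of the closure, in projective space over $T$, of the $F$-point whose coordinates are $g^N$ and the elements of $\Delta$. It is projective over $T$, by excellence. Its function field is $F$, because $\Gamma_0$ is a factor of $\Delta$. The locus $Z\subset\mc X$ where the coordinates from $\Delta$ vanish is finite over $T$. Let $\pi:\til{\mc X}\to\mc X$ be the normalized blowup of the ideal defined by these coordinates. It is an isomorphism outside $Z$. On $\til{\mc X}$ the fractional ideal $\Delta\mc O$ is invertible, and hence so are the fractional ideals generated by the factors of $\Delta$.

For a closed point $z\in\til{\mc X}$, let $Y_z$ be the set of $y\in Y$ with kernel zero that dominate the local ring $\mc O_z$. Every real valuation of $F$ that dominates $\mc O_z$ is positive on $t$, so it has a multiple in $Y_z$. Since $\mc O_z$ is normal and noetherian, $Y_z$ is nonempty and
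\begin{equation}\label{valcrit}
\mc O_z=\{c\in F: y(c)\ge0\text{ for all }y\in Y_z\}.
\end{equation}
For $y\in Y_z$, the number $y(\Delta)-y(g^N)=N\theta(y)+y(\Gamma_1)$ is positive if and only if $\pi(z)\in Z$. By the choice of $i$ and $N$, it follows that $Y_z\subseteq C$ if $\pi(z)\in Z$, and that $Y_z\subseteq W$ otherwise.

\smallskip
\textit{The sheaves.} On $\til{\mc X}$, let $\mc I_\alpha=(\Gamma_\alpha\mc O)(\Gamma'\mc O)^{-1}$. A generator of $\mc I_\alpha$ at $z$ has value $\varphi_\alpha(y)$ at each $y\in Y_z$. Put
\[\mc P=\sum\mc I_\alpha x_\alpha,\qquad \mc E=\mc P+\Gamma_0^2\mc O^n=(\Gamma'\mc O)^{-1}\cdot\mc O\,\Xi .\]
Since $\Gamma''\mc O$ is invertible, locally one of the minors divides all the others, so $\mc E$ is locally free of rank $n$ by Cramer's rule. Let $\mc A\subset F^n$ be the dual of $\mc E$ with respect to $b$. Then $b(\mc P,\mc A)\subseteq\mc O$. By (\ref{small}) and (\ref{valcrit}), we have $q(\mc P)\subseteq t\mc O$, because $y(2t)\le2$. If $w\in\mc A_z$ and $y\in Y_z$, pairing $w$ with $\Gamma_0^2\mc O^n$ gives $y(2a_iw_i)\ge2$ for all $i$. So $y(w)\ge1$, and therefore $q(\mc A)\subseteq\mc O$.

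Suppose that $\pi(z)\notin Z$. The rank of the pairing of $\mc P$ and $\mc A$ at $z$ is the dimension of the image of $\mc P_z$ in the fiber of $\mc E$. If this is less than $\rho$, then $\mc E_z/\Gamma_0^2\mc O_z^n$ is generated by $\rho-1$ elements, by Nakayama's Lemma. Take $y\in Y_z\subseteq W$, take $\rho$ indices $\alpha$ with $y\in C_\alpha$, and let $p_\alpha$ generate $\mc I_{\alpha,z}x_\alpha$. Then there are elements $c_\alpha$ of the valuation ring of $y$, one of them a unit, with $y(\sum c_\alpha p_\alpha)\ge-2$. But the $p_\alpha$ are independent at $y$ and have $y(p_\alpha)\le-4$, which contradicts (\ref{indep}). So the rank is at least $\rho$.

Suppose that $\pi(z)\in Z$. On $Y_z\subseteq C_0$ we have $\varphi_0=-y(h)$. So $\mc I_{0,z}=h^{-1}\mc O_z$ by (\ref{valcrit}), and $x_*$ generates $\mc I_{0,z}x_0$. The other generators of $\mc E_z$ have values at least $-4$. Since $b(x_*,w_*)=1$ and $y(w_*)>5$, it follows from (\ref{bounds}) and (\ref{valcrit}) that $w_*\in\mc A_z$. As $\pi$ is proper, $x_*$ and $w_*$ are therefore sections of $\pi_*\mc P$ and $\pi_*\mc A$ near each closed point of $Z$. The pairing of these sheaves is thus nonzero at those points.

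Since $\pi_*\mc O=\mc O$, the coherent sheaves $\pi_*\mc P$ and $\pi_*\mc A$ satisfy all the hypotheses of Theorem~\ref{lift}. So $q$ is isotropic, a contradiction.
\end{proof}

\begin{cor}\label{witt}
Let $T$ and $F$ be as in Notation~\ref{notation}. If $q$ is a regular form over $F$ of dimension at least $2^{d+1}+2d+2$, and $i_W(q_{F_v})\ge2d+1$ for all $v\in\Omega_F$, then $q$ is isotropic.
\end{cor}

\begin{proof}
Diagonalize $q$, and choose a regular finitely generated $K$-algebra $A$ with fraction field $F$ in which the entries are units. For a nonzero prime $\mf p$, the order function of $A_{\mf p}$ is a discrete valuation $v\in\Omega_F$ whose residue field is purely transcendental over that of $\mf p$. So the Witt index of $q$ over the residue field of $\mf p$ equals $i_W(q_{F_v})$, and Theorem~\ref{lgp} applies.
\end{proof}

\section{Quadratic forms}\label{quadratic}

In this section we verify the local hypotheses of Theorem~\ref{lgp} and prove the main theorem. We let $T$ be an excellent henselian discrete valuation ring with fraction field $K$ of characteristic unequal to $2$, and with arbitrary residue field $k$. We begin with some standard bounds.

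\begin{lem}\label{lower}
\begin{enumerate}
\item[(a)] If a field $F$ has a discrete valuation with residue field $E$, then $u(F)\ge2u(E)$.
\item[(b)] For every $d\ge0$ we have $u_{d+1}(k)\ge2u_d(k)$ and $u_d(K)\ge2u_d(k)$.
\item[(c)] If $\cha E=2$, then $[E:E^2]\le u(E)\le2[E:E^2]$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A lift $q$ of an anisotropic form over $E$ takes unit values on primitive vectors, so all its values on nonzero vectors have even valuation. Hence $q\perp\varpi q$ is anisotropic for a uniformizer $\varpi$.

(b) Let $E/k$ be finitely generated of transcendence degree $d$. For the first inequality, apply (a) to $E(x)$. For the second, start with the Gauss valuation on $K(x_1,\dots,x_d)$ and adjoin roots of lifts of minimal polynomials. This gives a finite extension with a discrete valuation whose residue field is $E$.

(c) A diagonal form is anisotropic if and only if its entries are linearly independent over $E^2$. Every form restricts to a diagonal form on a subspace of at least half the dimension.
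\end{proof}

We recall the graded form attached to an anisotropic form (see \cite{ET}). Let $v$ be a real valuation on a field $F$, with value group $G$ and residue field $E$. Let $q$ be a form on $F^n$, with polar form $b$, that is anisotropic over $F_v$. Put $\alpha(x)=\frac12v(q(x))$. Hensel's Lemma, applied to $q(x+\xi x')$, shows that $v(b(x,x'))\ge\alpha(x)+\alpha(x')$. Hence $\alpha(x+x')\ge\min(\alpha(x),\alpha(x'))$.

Let $\bF=\gr F$ and $\bV=\gr F^n$ be the graded objects associated to $v$ and $\alpha$. Nonzero homogeneous elements of $\bF$ are invertible, so linear algebra applies to graded $\bF$-modules. The form $q$ induces a graded form $\til q:\bV\to\bF$ that is nonzero on nonzero homogeneous elements. The space $\bV$ is the sum of $[G:2G]$ parts, according to the class of the degree in $\frac12G/G$, and each part comes from an anisotropic form over $E$. Thus
\begin{equation}\label{springer}
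\dim\bV\le[G:2G]\,u(E).
\end{equation}

Let $\bR$ be the radical of the polar form of $\til q$. Lift a homogeneous basis of a graded complement of $\bR$ to $F^n$, and let $V'$ be the subspace orthogonal to these lifts. Then
\begin{equation}\label{radical}
\gr V'\subseteq\bR,\qquad n\le\dim V'+\dim\bV-\dim\bR .
\end{equation}
If $\cha E\ne2$, then $\bR=0$, so $V'=0$ and $n\le[G:2G]u(E)$. If $\cha E=2$, the dimension of $V'$ can exceed that of $\bR$, because of defect. The next proof bounds their ratio.

\begin{prop}\label{local}
Let $F/K$ be finitely generated of transcendence degree $d\ge0$, and let $v$ be a real valuation of $F$ that extends the valuation of $K$. If a form $q$ over $F$ is anisotropic over $F_v$, then $\dim q\le2u_d(k)$.
\end{prop}

\begin{proof}
We may assume that $u_d(k)$ is finite. Replacing $F$ by its compositum with the completion of $K$ inside $F_v$, we may assume that $K$ is complete; this does not increase $d$. We use the notation above, and let $e$ be the transcendence degree of $E/k$. By Abhyankar's inequality, $G$ has rational rank at most $d+1-e$. So $[G:2G]\le2^{d+1-e}$. Also $u(E)\le u_e(k)$. By (\ref{springer}) and Lemma~\ref{lower}(b), we get $\dim\bV\le2u_d(k)$. This proves the result if $\cha k\ne2$.

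Suppose that $\cha k=2$. Put $\beta_0=2^{d+1}[k:k^2]$, so that $\beta_0\le2u_d(k)$ by Lemma~\ref{lower}(c). The squares in $\bF$ form a graded subfield $\bF^2$. Its index
\[\beta=[\bF:\bF^2]=[G:2G]\,[E:E^2]\]
is a power of $2$ and is at most $\beta_0$. Write $s=\dim\bR$ and $\dim\bV=2r+s$. The polar form is alternating, so it vanishes on a graded subspace of dimension $r+s$. There $\til q$ is additive, injective and semilinear for the Frobenius map. Hence $r+s\le\beta$. We will show that
\begin{equation}\label{defect}
\dim V'\le s\beta_0/\beta .
\end{equation}
This suffices, by (\ref{radical}). If $\beta=\beta_0$, it gives $n\le\dim\bV\le2u_d(k)$. If $\beta\le\beta_0/2$, it gives
\[n\le2r+s\beta_0/\beta\le(r+s)\beta_0/\beta\le\beta_0\le2u_d(k).\]

Choose a finitely generated $K$-algebra $A$ with fraction field $F$. Let $A_N$ be the span of the monomials of degree at most $N$ in a fixed set of generators. For large $N$, its dimension is a polynomial in $N$ of degree $d$. Since $K$ is complete and discretely valued, every finite-dimensional normed $K$-vector space has an orthogonal basis. So passing to graded spaces over $\bK=\gr K$ preserves dimension. Note that $[\bK:\bK^2]=2[k:k^2]$.

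For a graded $\bF^2$-subspace $D\subseteq\bF$, define
\[\mu(D)=\lim\frac{\dim_{\bK^2}(D\cap\gr A_N)}{\dim_{\bK^2}\gr A_N},\]
where the limit is taken along a fixed nonprincipal ultrafilter on the even natural numbers. Then $\mu(\bF)=1$, and
\[\mu(D_1+D_2)+\mu(D_1\cap D_2)\ge\mu(D_1)+\mu(D_2).\]
Let $\til a$ be the initial form of a nonzero $a\in A_l$. Both $\gr A_{N-l}$ and $\til a\gr A_{N-l}$ have codimension $o(N^d)$ in $\gr A_N$. So $\mu(\til aD)=\mu(D)$. It follows that $\mu$ is invariant under multiplication by all nonzero homogeneous elements of $\bF$.

We claim that $\mu(D)\le(\dim D)/\beta$, where dimensions are taken over $\bF^2$. Let $\sigma$ be the supremum of $\mu(D)/\dim D$ over all $D\neq0$, and let $\delta(D)=\sigma\dim D-\mu(D)$. Then $\delta\ge0$, and hence $\delta(D_1+D_2)\le\delta(D_1)+\delta(D_2)$. For any $D\ne0$, the space $\bF$ is a sum of $\beta$ homogeneous multiples of $D$. So $\delta(\bF)\le\beta\,\delta(D)$. As $\delta(D)$ can be made arbitrarily small, $\delta(\bF)=0$. Thus $\sigma=1/\beta$, proving the claim.

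Now let $D=\til q(\bR)$, which has dimension $s$. Fix a basis of $V'$, and let $V_N$ consist of the vectors whose coordinates lie in $A_N$. Choosing the basis so that the coefficients of $q|_{V'}$ lie in $A$, we have $q(V_N)\subseteq A_{2N+l}$ for a fixed even $l$. By (\ref{radical}), $\til q$ maps $\gr V_N$ injectively and semilinearly into $D\cap\gr A_{2N+l}$. Therefore
\[\dim V'\cdot\dim_KA_N\le\dim_{\bK^2}(D\cap\gr A_{2N+l}).\]
Dividing by $\dim_KA_N$ and passing to the limit gives
\[\dim V'\le2^d\cdot2[k:k^2]\cdot\mu(D)\le\beta_0s/\beta ,\]
which is (\ref{defect}).
\end{proof}

We can now prove the main result. We use the theorem of Springer that an anisotropic form stays anisotropic over an extension of odd degree (\cite{EKM}, Corollary~18.5). The same then holds for a union of such extensions, which we call an \textit{odd extension}. If $K'/K$ is odd and $F\supseteq K$, then some compositum $FK'$ is odd over $F$, because an algebra of odd dimension has a residue field of odd degree.

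\begin{thm}\label{main}
Let $T$ be an excellent henselian discrete valuation ring with residue field $k$, whose fraction field $K$ has characteristic unequal to $2$. Then $u_d(K)=2u_d(k)$ for all $d\ge0$.
\end{thm}

\begin{proof}
By Lemma~\ref{lower}(b), it remains to prove that $u_d(K)\le U$, where $U=2u_d(k)$ may be assumed finite. We use induction on $d$, for all $T$ at once. Let $F/K$ be finitely generated of transcendence degree $d$, and let $q$ be a regular diagonal form over $F$ of dimension $n>U$. If $d=0$, then $q$ is isotropic over the completion of $F$ by Proposition~\ref{local}, and so over the henselian field $F$. Let $d\ge1$.

First suppose that $u_0(k)=1$. Then $k$ has no inseparable extension of even degree, by Lemma~\ref{lower}(c). It has no Galois extension of even degree, since such an extension has a quadratic step, whose norm form is anisotropic. So $\bar k/k$ is odd. Adjoining roots of lifts of irreducible polynomials, we obtain an odd extension $K_1/K$ that is discretely valued with residue field $\bar k$. Its perfect closure $K_2$ is also odd over $K$, since $\cha K\ne2$.

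A complete discretely valued field with algebraically closed residue field is $C_1$ (\cite{Lang}). This applies to the completion of each finite extension of $K_1$. A perfect henselian field of rank one is existentially closed in its completion (\cite{Kuh}). Hence $K_2$ is $C_1$, and an odd compositum $FK_2$ is $C_{d+1}$ by the Tsen--Lang theorem (\cite{Serre}, II.4.5). Since $n>U\ge2^{d+1}$, the form $q$ is isotropic over $FK_2$, and hence over $F$.

Now suppose that $u_0(k)\ge2$, so that $U\ge2^{d+2}$. If $k$ is finite, replace $T$ by the union of its unramified extensions of degrees $3^i$, which is again excellent, and replace $F$ by an odd compositum. This does not increase $u_d(k)$. So we may assume that $k$ is infinite, with $n>U\ge\max(2u_d(k),2^{d+2})$. We check the hypotheses of Theorem~\ref{lgp}. The dimension condition holds because $2^{d+2}+1\ge2^{d+1}+2d+2$.

Let $v\in\Omega_F$. If $v$ is nontrivial on $K$, then $q$ is isotropic over $F_v$ by Proposition~\ref{local}. Otherwise its residue field $E$ contains $K$, so $\cha E\ne2$. If the value group $G$ has rational rank $r\ge1$, then $E/K$ has transcendence degree $e\le d-r$. By induction and Lemma~\ref{lower}(b),
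\[[G:2G]\,u(E)\le2^ru_e(K)=2^{r+1}u_e(k)\le U<n .\]
So $q$ is isotropic over $F_v$, by the discussion preceding Proposition~\ref{local}. This proves condition (a).

Let $A$ be any finitely generated $K$-algebra with fraction field $F$ in which the entries of $q$ are units. The residue field of a nonzero prime has transcendence degree less than $d$ over $K$. By induction, its $u$-invariant is at most $2u_{d-1}(k)\le U/2$. So the Witt index of $q$ over this field is at least
\[(n-U/2)/2>U/4\ge2^d\ge2d .\]
This proves condition (b), and $q$ is isotropic by Theorem~\ref{lgp}.
\end{proof}

The case $d=1$ says that $u_s(K)=2u_s(k)$, with no hypothesis on $k$. The next corollary contains the conjecture of \cite{PS14} as the case $d=1$.

\begin{cor}\label{dyadic}
Suppose that $\cha K=0$ and $\cha k=2$. Then every finitely generated extension $F/K$ of transcendence degree $d$ satisfies
\[2^{d+1}[k:k^2]\le u(F)\le2^{d+2}[k:k^2].\]
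\end{cor}

\begin{proof}
If $E/k$ is finitely generated of transcendence degree $d$, then $[E:E^2]=2^d[k:k^2]$. So the upper bound follows from Theorem~\ref{main} and Lemma~\ref{lower}(c). Extending a Gauss valuation to $F$ gives a discrete valuation whose residue field is such a field $E$. So the lower bound follows from parts (a) and (c) of that lemma.
\end{proof}

\begin{cor}\label{sharp}
In the situation of Corollary~\ref{dyadic}, let $[k:k^2]=2^m$ be finite.
\begin{enumerate}
\item[(a)] If $k$ is separably closed, then $u(F)=2^{d+m+1}$.
\item[(b)] If $k$ is finitely generated over $\mathbb F_2$, then $u(F)=2^{d+m+2}$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) By Ershov's theorem (\cite{Ers}), separably closed fields with the same characteristic and degree of imperfection are elementarily equivalent. So $k$ is elementarily equivalent to the separable closure of $\ov{\mathbb F}_2(x_1,\dots,x_m)$, and is therefore $C_m$. Thus $u_d(k)\le2^{d+m}$, and Theorem~\ref{main} gives $u(F)\le2^{d+m+1}$. The reverse inequality is in Corollary~\ref{dyadic}.

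(b) Here $k$ has transcendence degree $m$ over $\mathbb F_2$. A chain of $d+m+1$ discrete valuations leads from $F$ to a finite field, whose $u$-invariant is $2$. So $u(F)\ge2^{d+m+2}$ by Lemma~\ref{lower}(a). The reverse inequality is in Corollary~\ref{dyadic}.
\end{proof}

\begin{rem}\label{char2}
One would like Theorem~\ref{main} to hold also for $K=k((t))$ with $\cha k=2$. In that case the proof of Lemma~\ref{lower} gives
\[2u_d(k)\le u_d(K)\le2^{d+2}[k:k^2].\]
So the formula holds when $u_d(k)=2^{d+1}[k:k^2]$, but we have not proved it in general. The induction would have to include singular forms, and a singular form of large dimension may have a nonsingular part that is too small for Proposition~\ref{cells}. We also do not claim that the numerical hypotheses of Theorem~\ref{lgp} are optimal.
\end{rem}

\begin{thebibliography}{MMW91}

\bibitem[BDM25]{BDM} K.~J. Becher, N.~Daans and V.~Mehmeti, \emph{The $u$-invariant of function fields in one variable}, arXiv:2502.13086.

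\bibitem[BFJ16]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Singular semipositive metrics in non-Archimedean geometry}, J. Algebraic Geom. \textbf{25} (2016), 77--139.

\bibitem[BL96]{BL} B.~Bollob\'as and I.~Leader, \emph{Sums in the grid}, Discrete Math. \textbf{162} (1996), 31--48.

\bibitem[CPS12]{CPS} J.-L. Colliot-Th\'el\`ene, R.~Parimala and V.~Suresh, \emph{Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves}, Comment. Math. Helv. \textbf{87} (2012), 1011--1033.

\bibitem[EKM08]{EKM} R.~Elman, N.~Karpenko and A.~Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc., 2008.

\bibitem[Ers67]{Ers} Yu.~L. Ershov, \emph{Fields with a solvable theory}, Soviet Math. Dokl. \textbf{8} (1967), 575--576.

\bibitem[ET11]{ET} M.~A. Elomary and J.-P. Tignol, \emph{Springer's theorem for tame quadratic forms over Henselian fields}, Math. Z. \textbf{269} (2011), 309--323.

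\bibitem[FOS12]{FOS} R.~Fr\"oberg, G.~Ottaviani and B.~Shapiro, \emph{On the Waring problem for polynomial rings}, Proc. Natl. Acad. Sci. USA \textbf{109} (2012), 5600--5602.

\bibitem[HB10]{HB} D.~R. Heath-Brown, \emph{Zeros of systems of $p$-adic quadratic forms}, Compos. Math. \textbf{146} (2010), 271--287.

\bibitem[HHK09]{HHK} D.~Harbater, J.~Hartmann and D.~Krashen, \emph{Applications of patching to quadratic forms and central simple algebras}, Invent. Math. \textbf{178} (2009), 231--263.

\bibitem[Kuh16]{Kuh} F.-V. Kuhlmann, \emph{The algebra and model theory of tame valued fields}, J. Reine Angew. Math. \textbf{719} (2016), 1--43.

\bibitem[Lan52]{Lang} S.~Lang, \emph{On quasi algebraic closure}, Ann. of Math. \textbf{55} (1952), 373--390.

\bibitem[Lee13]{Leep} D.~B. Leep, \emph{The $u$-invariant of $p$-adic function fields}, J. Reine Angew. Math. \textbf{679} (2013), 65--73.

\bibitem[Meh19]{Meh} V.~Mehmeti, \emph{Patching over Berkovich curves and quadratic forms}, Compos. Math. \textbf{155} (2019), 2399--2438.

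\bibitem[MMW91]{MMW} P.~Mammone, R.~Moresi and A.~R. Wadsworth, \emph{$u$-invariants of fields of characteristic $2$}, Math. Z. \textbf{208} (1991), 335--347.

\bibitem[Ost65]{Ost} P.~A. Ostrand, \emph{Dimension of metric spaces and Hilbert's problem 13}, Bull. Amer. Math. Soc. \textbf{71} (1965), 619--622.

\bibitem[PS10]{PS10} R.~Parimala and V.~Suresh, \emph{The $u$-invariant of the function fields of $p$-adic curves}, Ann. of Math. \textbf{172} (2010), 1391--1405.

\bibitem[PS14]{PS14} R.~Parimala and V.~Suresh, \emph{Period-index and $u$-invariant questions for function fields over complete discretely valued fields}, Invent. Math. \textbf{197} (2014), 215--235.

\bibitem[PS15]{PS15} R.~Parimala and V.~Suresh, \emph{On the $u$-invariant of function fields of curves over complete discretely valued fields}, Adv. Math. \textbf{280} (2015), 729--742.

\bibitem[Roq73]{Roq} P.~Roquette, \emph{Principal ideal theorems for holomorphy rings in fields}, J. Reine Angew. Math. \textbf{262/263} (1973), 361--374.

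\bibitem[Sch09]{Sch} C.~Scheiderer, \emph{The $u$-invariant of one-dimensional function fields over real power series fields}, Arch. Math. \textbf{93} (2009), 245--251.

\bibitem[Ser97]{Serre} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\end{thebibliography}

\end{document}
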